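\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{mydef}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Global solutions to the derivative NLS equation on the half-line with large boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the derivative nonlinear Schr\"odinger (DNLS) equation $iu_t+u_{xx}+i(|u|^2u)_x=0$ on the half-line $x>0$ has a unique global solution for all compatible initial and Dirichlet data of class $H^1$. Neither the initial nor the boundary data need to be small, and the solution depends on both in a Lipschitz way. The equation is mass-critical, and the boundary data destroy the conservation of mass. The main new ingredient is an estimate for the time integral of the unknown Neumann value which is sublinear in the mass. It is derived from the growth of the transfer matrices of the Lax system in the spectral parameter.
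\end{abstract}

\tableofcontents

\section{Introduction}

We study the initial-boundary value problem for the derivative nonlinear Schr\"odinger (DNLS) equation on $\R^+=(0,\infty)$,
\begin{equation}\label{dnls}
\left\{\begin{array}{l} iu_t+u_{xx}+i(|u|^2u)_x=0,\quad t>0,\quad x>0,\\
u|_{t=0}=u_0,\qquad u|_{x=0}=h,\end{array}\right.
\end{equation}
where the initial data $u_0$ and the boundary data $h$ may be arbitrarily large.

On the whole line, global existence in $H^1(\R)$ was proved by Hayashi \& Ozawa \cite{Hayashi,HO92} for $\|u_0\|_{L^2}^2<2\pi$ and by Wu \cite{Wu2} for $\|u_0\|^2_{L^2}<4\pi$. Pelinovsky \& Shimabukuro \cite{PS} and Liu, Perry \& Sulem \cite{LPS} replaced smallness by spectral assumptions, using the inverse scattering transform. These assumptions were removed in weighted spaces by Jenkins {\em et al.} \cite{JLPS}. Later, Bahouri \& Perelman \cite{BP} treated all data in $H^{1/2}(\R)$, and Harrop-Griffiths {\em et al.} \cite{HKV,HKNV} reached $L^2(\R)$. For the circle, see \cite{BP2}. All the large-data results use the conservation of the spectral data.

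On the half-line the spectral data are not conserved, and much less is known. The sign of the nonlinearity also matters, because it can no longer be changed by reflecting $x$. Hayashi \& Ozawa \cite{HO16} obtained global solutions for $h=0$ and small mass, in a gauge-equivalent form. For the equation with the opposite sign,
\begin{equation}\label{opposite}
iu_t+u_{xx}-i(|u|^2u)_x=0,\quad t>0,\quad x>0,
\end{equation}
Wu \cite{Wu1} proved that solutions with $h=0$, $u_0\in H^2(\R^+)$, $xu_0\in L^2(\R^+)$ and negative energy blow up in finite time. Nonzero boundary data were studied by Erdo\u{g}an, G\"urel \& Tzirakis \cite{EGT}. They developed the local theory for (\ref{opposite}) and proved global well-posedness when $\|u_0\|_{H^1(\R^+)}+\|h\|_{H^1(\R^+)}$ is small. Lenells \cite{Lenells} represented solutions through a Riemann--Hilbert problem by the method of Fokas \cite{Fokas}. That representation involves the unknown Neumann value and does not provide a priori bounds. We know of no global result for large boundary data, for either sign.

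To explain the difficulty, we set
\begin{equation}\label{densities}
\rho=|u|^2,\quad q=u_x+i\rho u,\quad p=\im(\bar uu_x)+\tfrac12\rho^2,\quad G(t)=q(t,0),
\end{equation}
and introduce the mass, momentum, and energy,
$$
M=\int_0^\infty\rho\,dx,\quad P=\int_0^\infty p\,dx,\quad
E=\int_0^\infty\left(|u_x|^2+\tfrac32\rho\im(\bar uu_x)+\tfrac12\rho^3\right)dx.
$$
The equation reads $u_t=iq_x$, and its solutions satisfy
\begin{equation}\label{MP}
M'=2\im(\bar hG)-\tfrac12|h|^4,\qquad P'=|G|^2-\im(\bar hh').
\end{equation}
For NLS equations with defocusing or sufficiently weak power nonlinearities, such balance laws and the coercivity of the energy lead to global existence \cite{CB,BSZ}; see \cite{FLL} for recent progress. For the DNLS equation the energy is coercive only when the mass is small. The mass, in turn, is driven by the unknown function $G$, and (\ref{MP}) bounds $G$ only in terms of the $H^1$ norm of the solution. The question is therefore {\em whether large boundary data can make the mass or the $H^1$ norm infinite in finite time}. We show that for (\ref{dnls}) they cannot.

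We use the Lax system of Kaup \& Newell \cite{KN},
\begin{equation}\label{lax}
\partial_x\psi=\mathcal U\psi,\qquad\partial_t\psi=\mathcal V\psi,
\end{equation}
where, with $z=\lambda^2$,
$$
\mathcal U=\left[\begin{matrix}-iz&\lambda u\\-\lambda\bar u&iz\end{matrix}\right],\qquad
\mathcal V=\left[\begin{matrix}-2iz^2+iz\rho&\lambda(2zu+iq)\\\lambda(-2z\bar u+i\bar q)&2iz^2-iz\rho\end{matrix}\right].
$$
The DNLS equation is equivalent to $\mathcal U_t-\mathcal V_x+[\mathcal U,\mathcal V]=0$.

Our starting point is the method of \cite{PS}, where global bounds are read off from the time evolution of the scattering data. Two features of that work are essential here. The first is that the problem is of focusing type for $z>0$ and of defocusing type for $z<0$. We use the focusing half-axis to bound the mass, and the defocusing half-axis to keep eigenvalues from appearing at high frequencies. The second is a triangular transformation, going back to \cite{KN}, which removes the growth of the potential in $\lambda$. We apply it also to the $t$-equation at $x=0$, where it removes the large terms created by $h$.

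We now specify the class of solutions and state the results.

\begin{mydef}
A solution of (\ref{dnls}) on $[0,T]$ is a function
$$
u\in\mathcal X_T:=C([0,T];H^1(\R^+))\cap L^4(0,T;W^{1,\infty}(\R^+))
$$
which satisfies the equation in the sense of distributions and takes the prescribed initial and boundary values. The solution is called strong if $h$ is smooth and $u\in C([0,T];H^2(\R^+))\cap C^1([0,T];L^2(\R^+))$.
\end{mydef}

\begin{thm}\label{main}
For every $u_0\in H^1(\R^+)$ and $h\in H^1_{\rm loc}([0,\infty))$ with $u_0(0)=h(0)$, and for every $T>0$, the problem (\ref{dnls}) has a unique solution on $[0,T]$. The map
$$
H^1(\R^+)\times H^1(0,T)\ni(u_0,h)\mapsto u\in\mathcal X_T
$$
is Lipschitz continuous on bounded sets of compatible data. If $u_0\in H^2(\R^+)$ and $h$ is smooth, then the solution is strong.
\end{thm}

The first step of the proof is the following estimate, whose constant does not depend on any derivative of the solution.

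\begin{thm}\label{mass}
There is an absolute constant $C$ with the following property. If $u$ is a strong solution on $[0,T]$ and $m:=1+\max_{[0,T]}M(t)$, then
\begin{equation}\label{holder}
\left|\int_{t_1}^{t_2}G(t)\,dt\right|\le Cm^{3/4}(t_2-t_1)^{1/4},\qquad0\le t_1<t_2\le T,
\end{equation}
and consequently
\begin{equation}\label{massbound}
m\le2+2\|u_0\|_{L^2}^2+CT\left(\|h\|_{L^\infty(0,T)}+\|h'\|_{L^1(0,T)}\right)^4.
\end{equation}
\end{thm}

\begin{remark}
The bound (\ref{massbound}) extends by approximation to all solutions of Theorem \ref{main}. For constant $h$ it grows like $T|h|^4$, which is the rate at which the constant solution $u\equiv h$ transports mass.
\end{remark}

\begin{remark}
By the blow-up theorem of \cite{Wu1}, Theorem \ref{main} is false for (\ref{opposite}). Theorem \ref{mass} remains true for (\ref{opposite}), with $G=(u_x-i\rho u)|_{x=0}$. Indeed, the substitution $u\mapsto\bar u(T-t,x)$ exchanges the two equations and preserves (\ref{holder}), and the term $\frac12|h|^4$, which changes sign, fits in the right-hand side of (\ref{massbound}).
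\end{remark}

\begin{remark}
Theorem \ref{main} has the same regularity assumptions as the small-data theorem of \cite{EGT}. We do not treat boundary data in $H^{3/4}$, and our $H^1$ bound grows very rapidly with $T$ and the size of the data.
\end{remark}

\begin{remark}
Trace formulas, the counting of eigenvalues by the mass, and the argument principle were used for the Cauchy problem in \cite{BP,HKV}. The use of the quadratic part of $\log a$ as a frequency-localized mass, and of scales which carry little mass, comes from \cite{KNV,HKV}. The local theory in Section 6 follows \cite{Hayashi,HO92,HO16}. We prove the versions of these tools that we need.
\end{remark}

Section 2 collects properties of the direct scattering transform on the half-line. Section 3 describes the time evolution. Theorem \ref{mass} is proved in Section 4. Section 5 gives the a priori bound in $H^1(\R^+)$, and Section 6 completes the proof of Theorem \ref{main}.

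\section{Direct scattering transform}

In this section $u\in L^2(\R^+)$ is fixed, and $\hat u$ is the unitary Fourier transform of its extension by zero. We write $\C^+$ for the upper half-plane and
$$
\Omega:=\{z\in\C:\ \re z<0<\im z\}
$$
for the second quadrant. The substitution $\psi=e^{izx}\Psi$ with $\Psi=[\lambda\beta,a]^t$ turns the first equation of (\ref{lax}) into
\begin{equation}\label{xsys}
\beta_x=-2iz\beta+ua,\qquad a_x=-z\bar u\beta.
\end{equation}

\subsection{Jost functions}

For $z\in\C^+$, no weight on $u$ is needed to construct the Jost function.

\begin{lem}\label{jost}
For every $z\in\C^+$, the system (\ref{xsys}) has a unique bounded solution with $a\to1$ as $x\to\infty$. It is analytic in $z$, satisfies $\beta\to0$ as $x\to\infty$, and obeys
\begin{equation}\label{jostbound}
\|a\|_{L^\infty}\le\exp\left(\frac{|z|M}{2\im z}\right),\qquad
\|\beta\|_{L^\infty}\le\left(\frac{M}{4\im z}\right)^{1/2}\|a\|_{L^\infty}.
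\end{equation}
The map $L^2\ni u\mapsto(\beta,a)\in L^\infty$ is smooth. The Lipschitz constant of $u\mapsto a$ on a ball depends only on the radius and on $|z|/\im z$.
\end{lem}

\begin{proof}
Since $e^{-2izx}$ is unbounded, the problem is equivalent to
$$
\beta(x)=-\int_x^\infty e^{2iz(y-x)}u(y)a(y)\,dy,\qquad a(x)=1+z\int_x^\infty\bar u\beta\,dy.
$$
Eliminating $\beta$ gives a Volterra equation $a=1-Ka$, whose kernel is bounded by
$$
k(s)=|z||u(s)|\int_0^se^{-2(s-y)\im z}|u(y)|\,dy,\qquad\|k\|_{L^1}\le\frac{|z|M}{2\im z}.
$$
Hence $\|K^n\|\le\|k\|_{L^1}^n/n!$ on $L^\infty$, and the Neumann series converges. The bound on $\beta$ is the Cauchy--Schwarz inequality. The last two assertions hold because $K$ is a quadratic function of $u$, of norm at most $|z|M/(2\im z)$.
\end{proof}

For $z<0$, the Riccati equation associated with (\ref{xsys}) preserves a disk. The next proposition extends this property to nearby complex $z$, uniformly up to the real axis. We fix $\delta_0:=e^{-34}$.

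\begin{prop}\label{riccati}
Let $0<\gamma\le\pi/2$, and consider
\begin{equation}\label{ric}
w'=-\zeta w+f_1-\bar f_2w^2,\qquad|w(s_0)|\le\tfrac12,
\end{equation}
on an interval with left endpoint $s_0$. Assume that the coefficients are locally integrable and satisfy
$$
\gamma\le\re\zeta\le10\gamma,\qquad|f_1|,|f_2|\le f,\qquad|f_1-f_2|\le\gamma f,
$$
where the integral of $f$ over every subinterval of length at most $1$ is at most $\delta_0$. Then $w$ exists on the whole interval and $|w|<1$.
\end{prop}

\begin{proof}
Suppose that $s_1$ is the first point where $|w|=1$. Before $s_1$ we have $|w|'\le2f$, hence $s_1>s_0+\frac12$. The function $H=1-|w|^2$ satisfies
\begin{equation}\label{disk}
H'+2\left(\re\zeta+\re(\bar f_2w)\right)H=2\re\zeta+2\re\left((\bar f_2-\bar f_1)w\right)\ge2\gamma(1-f).
\end{equation}
Let $I(s)>0$ be the integrating factor. On any subinterval of $[s_0,s_1]$ of length at most $1$, we have $\max I\le e^{20\gamma+2\delta_0}\min I\le e^{33}\min I$. If the length is also at least $\frac12$, then the integral of $I(1-f)$ over the subinterval is at least $(\frac12-e^{33}\delta_0)\min I>0$. The interval $[s_0,s_1]$ can be partitioned into such subintervals. Thus $H(s_1)>0$, a contradiction.
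\end{proof}

The size of $u$ at the length scale $1/\kappa$ is measured by
$$
\delta(\kappa;u):=\sup_{x\ge0}\ \kappa^{1/2}\int_x^{x+1/\kappa}|u|\,dy\le\min\left\{\|u\|_{L^2},\ \kappa^{-1/2}\|u\|_{L^\infty}\right\}.
$$
The integral is at most $\int_0^{1/\kappa}u^*dy$, where $u^*$ is the decreasing rearrangement of $|u|$. Hardy's inequality therefore gives
\begin{equation}\label{hardy}
\int_0^\infty\delta(\kappa;u)^2\,\frac{d\kappa}\kappa\le4M.
\end{equation}

\begin{lem}\label{gap}
Assume that $\delta:=\delta(\kappa;u)\le\delta_0$. If $z=-\kappa e^{-i\gamma}$ with $0<\gamma\le\pi/2$, then $a(x;z)\ne0$ for all $x\ge0$, and $w:=\kappa^{1/2}\beta/a$ satisfies $|w|<1$. For $z=\kappa e^{3\pi i/4}$, let $\mathcal L(u)$ be the value at $x=0$ of the continuous branch of $\log a(x;z)$ which vanishes at $x=\infty$. Then
\begin{equation}\label{quadratic}
c\int_{|\xi|\ge\kappa}|\hat u|^2d\xi-C\delta^2M\le\left|\mathcal L(u)+\frac{iM}2\right|\le C\int_\R\frac{|\xi||\hat u|^2}{\kappa+|\xi|}\,d\xi+C\delta^2M,
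\end{equation}
where $c$ and $C$ are positive absolute constants.
\end{lem}

\begin{proof}
In the variable $s=-\kappa x$, the function $w$ solves (\ref{ric}) with
\begin{equation}\label{xcoeff}
\zeta=-2iz/\kappa,\qquad f_1=-\kappa^{-1/2}u,\qquad f_2=e^{i\gamma}f_1.
\end{equation}
Here $\re\zeta=2\sin\gamma$, and $w\to0$ as $s\to-\infty$. Proposition \ref{riccati} gives $|w|<1$. Since $a$ and $\beta$ do not vanish simultaneously, $a$ has no zero.

For $\gamma=\pi/4$ we have $\re\zeta=\sqrt2$ and
$$
w(s)=\int_{-\infty}^se^{-\zeta(s-\sigma)}(f_1-\bar f_2w^2)\,d\sigma,\qquad\mathcal L(u)=\int_{-\infty}^0\bar f_2w\,ds.
$$
The first formula gives $|w|\le C\delta$. We insert it into the second one. As $\|f_1\|_{L^2(ds)}^2=M$, the term containing $w^2$ is $\mathcal O(\delta^2M)$ by Young's inequality. By Plancherel's theorem, the other term equals $-i\int z(2z+\xi)^{-1}|\hat u|^2d\xi$. Therefore
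$$
\mathcal L(u)+\frac{iM}2=\frac i2\int_\R\frac{\xi|\hat u|^2}{2z+\xi}\,d\xi+\mathcal O(\delta^2M).
$$
The upper bound in (\ref{quadratic}) is now clear. The lower bound follows from the identity $\im\frac{z\xi}{2z+\xi}=\frac{\xi^2\im z}{|2z+\xi|^2}$.
\end{proof}

\subsection{Scattering coefficients}

We write $a(z):=a(0;z)$ for the scattering coefficient, and we call its zeros in $\C^+$ eigenvalues. The following trace formulas are known, see \cite{KN,BP,HKV}.

\begin{lem}\label{trace}
Let $u\in C_c^\infty(\R^+)$. Then there are finitely many eigenvalues $z_j=|z_j|e^{i\theta_j}$, $0<\theta_j<\pi$, listed with multiplicity. The measure $d\mu=-(\pi s)^{-1}\log|a(s)|\,ds$ on $\R$ is nonnegative, and
\begin{equation}\label{factor}
a(z)=e^{-iM/2}\prod_j\frac{z-z_j}{z-\bar z_j}\,\exp\left(i\int_\R\frac{s\,d\mu(s)}{s-z}\right),\qquad z\in\C^+.
\end{equation}
Moreover,
\begin{equation}\label{traces}
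\begin{gathered}
M=2\mu(\R)+4\sum_j\theta_j,\qquad P=-4\int s\,d\mu-8\sum_j\im z_j,\\
E=8\int s^2d\mu+8\sum_j\im(z_j^2).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
The Jost function equals $(0,1)$ to the right of the support of $u$, so it is entire in $z$. For real $z$, (\ref{xsys}) gives $|a|^2+z|\beta|^2=1$. Hence $\mu\ge0$, and $a(x;z)\ne0$ for all $x\ge0$ and $z\le0$.

As in \cite{PS}, the transformation $b=2iz\beta-ua$ leads to a system of Zakharov--Shabat type,
$$
a_x=\tfrac i2(\rho a+\bar ub),\qquad b_x=-2izb-\tfrac i2\rho b-\left(u_x+\tfrac i2\rho u\right)a,
$$
whose potential does not depend on $z$. Integration by parts in its Volterra equations gives complete asymptotic expansions in powers of $1/z$. They are uniform in $x$ and in $0\le\arg z\le\pi$, they can be differentiated in $x$, and they begin with $a\sim\exp(-\frac i2\int_x^\infty\rho\,dy)$ and $b=\mathcal O(1/z)$. Thus $v:=\beta/a\sim\sum_{k\ge1}v_kz^{-k}$, and the equation $v_x=-2izv+u+z\bar uv^2$ yields
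$$
v_1=\frac u{2i},\qquad v_2=\frac{u_x}4+\frac{i\rho u}8,\qquad v_3=\frac i2\partial_xv_2-\frac12\rho v_2.
$$
It follows that
\begin{equation}\label{expansion}
\log a(z)=z\int_0^\infty\bar uv\,dx=-\frac{iM}2+\frac{iP}{4z}-\frac{iE}{8z^2}+\mathcal O(z^{-3}).
\end{equation}
In particular, $a$ has finitely many zeros in the closed upper half-plane, and $\log|a(s)|=\mathcal O(s^{-3})$ on $\R$. Since also $a(0)=1$, the integral $\int(1+s^2)d\mu$ is finite. Formula (\ref{factor}) is the factorization of $e^{iM/2}a$ into a Blaschke product and an outer function. Comparing it with (\ref{expansion}) as $z\to i\infty$ gives the formulas for $P$ and $E$.

On $(-\infty,0]$, the function $z\int\bar uv\,dx$ is a continuous branch of $\log a$. Hence $\arg a$ increases by $M/2$ along this half-axis. In (\ref{factor}), the $j$th factor gains the argument $2\theta_j$ and the exponential gains $\mu(\R)$. This proves the formula for $M$.
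\end{proof}

We need three consequences. The first two are uniform with respect to the scale of $z$.

\begin{cor}\label{conseq}
Let $m\ge1$, and let $u\in L^2(\R^+)$ satisfy $M<m$.
\begin{itemize}
\item[(i)] For every $\eta\in(0,\pi/2)$, $\kappa>0$, and $x\ge0$,
$$
\int_\eta^{\pi-\eta}\big|\log\|\Psi(x;\kappa e^{i\theta})\|\big|\,d\theta\le C_\eta m,
$$
where $\|\Psi\|^2=|z||\beta|^2+|a|^2$ and $C_\eta$ depends only on $\eta$.
\item[(ii)] If $\zeta_1,\dots,\zeta_n\in\Omega$ satisfy $|\zeta_{k+1}|\ge4|\zeta_k|$ and $|a(\zeta_k)|<e^{-3m}$ for all $k$, then $n\le m$.
\item[(iii)] If $u\in C_c^\infty(\R^+)$, $P>0$, and $P^2>ME$, then there is an eigenvalue $z\in\Omega$ with
$$
-\im(z^2)\ge\frac{\pi(P^2-ME)}{4m^2},\qquad|z|\le\delta_0^{-2}\|u\|_{L^\infty}^2.
$$
\end{itemize}
\end{cor}

\begin{proof}
Assume first that $u\in C_c^\infty(\R^+)$. If $|z-z_j|\ge r|z|$, then $|z_j|\le(1+r^{-1})|z-z_j|$, so that
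\begin{equation}\label{green}
\log\left|\frac{z-\bar z_j}{z-z_j}\right|\le\frac{2\im z\,\im z_j}{|z-z_j|^2}\le\frac{2(1+r)}{r^2}\,\theta_j.
\end{equation}

(i) By translation we may take $x=0$. In view of (\ref{jostbound}), it suffices to bound the integral of the negative part of $\log|a|$. On the arc, the exponent in (\ref{factor}) is at most $C_\eta\mu(\R)$ in modulus. If $z_j$ is at distance at least $\kappa\sin(\eta/2)$ from the arc, then its contribution is at most $C_\eta\theta_j$ by (\ref{green}). Otherwise $\theta_j\ge\eta/2$, and the contribution is again at most $C_\eta\theta_j$, because the logarithmic singularity is integrable. We sum over $j$ by using (\ref{traces}). The bound extends to $u\in L^2$ by Lemma \ref{jost} and Fatou's lemma.

(ii) The inequalities involving $u$ are strict, so we may approximate $u$ by a function in $C_c^\infty(\R^+)$. Let $z\in\Omega$, and suppose that there is no eigenvalue within distance $|z|/2$ of $z$. We use (\ref{green}) with $r=\frac12$, together with $s\im z\le\frac12|s-z|^2$ for real $s$, to obtain
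$$
\log|a(z)|\ge-12\sum_j\theta_j-\tfrac12\mu(\R)\ge-3M.
$$
Hence each of the disjoint disks $|z-\zeta_k|\le|\zeta_k|/2$ contains an eigenvalue, whose argument is at least $\pi/3$. Then (\ref{traces}) gives $4\pi n/3\le M$.

(iii) By (\ref{traces}) and the Cauchy--Schwarz inequality, $P^2\le8M\int s^2d\mu$. Therefore $8\sum_j\im(z_j^2)\le E-P^2/M$. Only eigenvalues in $\Omega$ contribute negative terms to this sum, and there are at most $M/(2\pi)$ of them. This gives the first bound. The second one follows from Lemma \ref{gap}.
\end{proof}

\section{Time evolution}

Throughout this section, $u$ is a strong solution on $[0,T]$. We begin with the local balance laws. The mass current is
\begin{equation}\label{current}
J:=2\im(\bar uq)-\tfrac12\rho^2=2p+\tfrac12\rho^2\ge2p.
\end{equation}
The last inequality and the sign of $|G|^2$ in (\ref{MP}) are both reversed for equation (\ref{opposite}).

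\begin{lem}\label{balance}
For every smooth bounded $\chi$ whose derivative has bounded support,
\begin{equation}\label{locmass}
\frac d{dt}\int_0^\infty\chi\rho\,dx=\chi(0)J(t,0)+\int_0^\infty\chi'J\,dx.
\end{equation}
If in addition $\chi$ is constant near $0$, then
\begin{align}
\frac d{dt}\int_0^\infty\chi p\,dx&=\chi(0)\left(|G|^2-\im(\bar hh')\right)\nonumber\\
&\quad+\int_0^\infty\left[\chi'\left(|q|^2+\re(\bar u_xq)\right)+\chi''\re(\bar uq)\right]dx.\label{locmom}
\end{align}
Finally,
\begin{equation}\label{energy}
E'=-2\re\left(\bar u_x(t,0)h'\right)-\tfrac32|h|^2\im(\bar hh')+\tfrac12J(t,0)^2.
\end{equation}
\end{lem}

\begin{proof}
The equation gives $\rho_t+J_x=0$, which is (\ref{locmass}). For any function $u$ with the regularity of a strong solution, mollification in $t$ and integration by parts yield
\begin{align*}
\frac d{dt}\int\chi p&=-\chi(0)\im(\bar hh')+2\int\chi\im(\bar u_tq)-\int\chi'\im(\bar uu_t),\\
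E'&=-2\re(\bar u_x(t,0)h')-\tfrac32|h|^2\im(\bar hh')+2\re\int\bar u_t\left(-u_{xx}-3i\rho u_x+\tfrac32\rho^2u\right).
\end{align*}
In the first identity we insert $u_t=iq_x$, which gives $2\im(\bar u_tq)=-(|q|^2)_x$ and $\im(\bar uu_t)=\re(\bar uq_x)$. In the second identity, the expression in the last parentheses equals $iu_t+Ju$. The last term is therefore $\int J\rho_t=-\int JJ_x=\frac12J(t,0)^2$.
\end{proof}

Let $X_t(y,x;\lambda)$ be the transfer matrix of the first equation of (\ref{lax}) from $x$ to $y$ at time $t$. Let $Y_x(t_2,t_1;\lambda)$ be the transfer matrix of the second equation from $t_1$ to $t_2$ at the point $x$. Both are entire in $\lambda$ and have unit determinant.

\begin{lem}\label{evolution}
We have
\begin{equation}\label{flat}
Y_y(t_2,t_1)X_{t_1}(y,x)=X_{t_2}(y,x)Y_x(t_2,t_1).
\end{equation}
For $z\in\C^+$, the function $e^{izx+2iz^2t}\Psi(t,x;z)$ solves both equations of (\ref{lax}). In particular, at $x=0$,
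\begin{equation}\label{tsys}
\begin{aligned}
\beta_t&=(-4iz^2+iz|h|^2)\beta+(2zh+iG)a,\\
a_t&=-iz|h|^2a+z(-2z\bar h+i\bar G)\beta.
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
The compatibility condition holds in $C([0,T];L^2)$. It shows that the matrix $\partial_tX_t(y,x)-\mathcal V(t,y)X_t(y,x)+X_t(y,x)\mathcal V(t,x)$ solves the first equation of (\ref{lax}) in $y$. This matrix vanishes at $y=x$, hence everywhere, which proves (\ref{flat}).

By Lemma \ref{jost}, $\Psi$ is of class $C^1$ in $t$. The vector $\Psi_t-(\mathcal V-2iz^2)\Psi$ solves the same equation in $x$ as $\Psi$. It is bounded, and its second component tends to zero as $x\to\infty$. By the uniqueness in Lemma \ref{jost}, it is zero.
\end{proof}

\section{Estimates on the mass}

Let $u$ be a strong solution on $[0,T]$, and let $m=1+\max_{[0,T]}M(t)$. All constants in this section are absolute.

The integral of $q$ in time is a Taylor coefficient of $Y_x$ at $\lambda=0$. To estimate it, we need to bound $Y_x$ in a full disk of the spectral parameter. The Jost function controls only one column of $Y_x$, and the other column may a priori grow with the derivatives of $u$. We show that this growth disappears away from the boundary.

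\subsection{Growth of the transfer matrices}

We have $\mathcal V(-\lambda)=\sigma_3\mathcal V(\lambda)\sigma_3$, where $\sigma_3={\rm diag}(1,-1)$, and $\mathcal V(\bar\lambda)=-\mathcal V(\lambda)^*$. Hence $Y_x$ is unitary for real $\lambda$, and
$$
\varphi_x(t_2,t_1;z):=\log\|Y_x(t_2,t_1;\lambda)\|
$$
depends on $\lambda$ only through $z=\lambda^2$. Here $\|\cdot\|$ is the operator norm. The function $\varphi_x$ is continuous, nonnegative, and subharmonic in $z$, and it is invariant under $z\mapsto\bar z$. It is also subadditive with respect to the time interval.

\begin{lem}\label{onestep}
Let $\tau=t_2-t_1\ge0$, $\ell=y-x\ge0$, and $z\in\C^+$. Let $D(z)$ be the sum of $\big|\log\|\Psi\|\big|$ over the four corners of $[t_1,t_2]\times[x,y]$. Then
\begin{equation}\label{step}
\varphi_y\le\max\{\varphi_x-2\ell\im z,\,0\}+2|z|^2\tau+(|z|\ell m)^{1/2}+D(z)+2.
\end{equation}
\end{lem}

\begin{proof}
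At each corner, complete the unit vector $\Psi/\|\Psi\|$ to an orthonormal basis with unit determinant. By Lemma \ref{evolution}, the transfer matrices are triangular in these bases:
$$
Y_x=\left[\begin{matrix}\alpha&\sigma\\0&\alpha^{-1}\end{matrix}\right],\qquad
X_{t_j}=\left[\begin{matrix}\xi_j&s_j\\0&\xi_j^{-1}\end{matrix}\right],\quad j=1,2,
$$
where
$$
\alpha=e^{2iz^2\tau}\frac{\|\Psi(t_2,x)\|}{\|\Psi(t_1,x)\|},\qquad
\xi_j=e^{iz\ell}\frac{\|\Psi(t_j,y)\|}{\|\Psi(t_j,x)\|}.
$$
We have $|\sigma|\le e^{\varphi_x}$, and Gronwall's inequality gives
$$
|s_j|\le\|X_{t_j}\|\le\exp\left(\ell\im z+|\lambda|\int_x^y|u|\right)\le\exp\left(\ell\im z+(|z|\ell m)^{1/2}\right).
$$
By (\ref{flat}), the matrix $Y_y$ has diagonal entries $(\alpha\xi_2/\xi_1)^{\pm1}$, and its upper right entry is
$$
\xi_1\xi_2\sigma-\alpha\xi_2s_1+\alpha^{-1}\xi_1s_2.
$$
The first term is at most $\exp(\varphi_x-2\ell\im z+D)$ in modulus. In each of the other two terms, the factor $e^{-\ell\im z}$ in $|\xi_j|$ cancels the growth of $s_1$ or $s_2$. These two terms and the diagonal entries are therefore at most $\exp(2|z|^2\tau+(|z|\ell m)^{1/2}+D)$. Since $\log5<2$, the bound (\ref{step}) follows.
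\end{proof}

We iterate this inequality from high frequencies to low frequencies. Each step costs a layer near the boundary, and the widths of the layers form a geometric series.

\begin{lem}\label{growth}
There are absolute constants $K$ and $\Lambda$ such that, for every $\kappa>0$,
\begin{equation}\label{Hk}
\varphi_y(t_2,t_1;z)\le Km\quad\mbox{if}\quad|z|\le\kappa,\quad0\le t_2-t_1\le\frac m{\kappa^2},\quad y\ge\frac{\Lambda m}\kappa.
\end{equation}
\end{lem}

\begin{proof}
Let $\eta=\pi/48$ and $\Lambda=2K/\sin\eta$, where $K\ge3$ is chosen below. The functions $u$ and $q$ are bounded on $[0,T]\times\R^+$. Hence, if $\kappa$ exceeds a threshold depending on $u$, then $\|\mathcal V\|\le3\kappa^2$ for $|z|\le\kappa$, and (\ref{Hk}) holds. It remains to show that (\ref{Hk}) for $2\kappa$ implies (\ref{Hk}) for $\kappa$.

Let $t_1$, $t_2$, $y$ be as in (\ref{Hk}), and set $\ell=\Lambda m/(2\kappa)$ and $x=y-\ell\ge\ell$. We split $[t_1,t_2]$ into four equal parts and use the hypothesis for $2\kappa$. This gives
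$$
\varphi_x\le4Km,\qquad\varphi_y\le4Km\qquad\mbox{for }|z|\le2\kappa.
$$
On the arc $z=2\kappa e^{i\theta}$, $\eta\le\theta\le\pi-\eta$, we have $2\ell\im z\ge2\Lambda m\sin\eta=4Km$. There Lemma \ref{onestep} yields
$$
\varphi_y\le(10+\Lambda^{1/2})m+D(z).
$$
By Corollary \ref{conseq}(i), the integral of $D$ in $\theta$ over the arc is at most $4C_\eta m$. The same bounds hold on the conjugate arc. The rest of the circle $|z|=2\kappa$ has relative length $2\eta/\pi$, and on it we use $\varphi_y\le4Km$.

The Poisson kernel of this circle is at most $3$ at points with $|z|\le\kappa$. By subharmonicity, at such points
$$
\varphi_y\le3\left(\frac{8\eta}\pi K+10+\Lambda^{1/2}+2C_\eta\right)m
=\left(\frac K2+30+6C_\eta+3\left(\frac{2K}{\sin\eta}\right)^{1/2}\right)m.
$$
This is at most $Km$ if $K$ is a sufficiently large absolute constant.
\end{proof}

\subsection{Estimates on the Neumann value}

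Lemma \ref{growth} bounds $Y_y$ by an exponential of the mass. Unitarity on the focusing axis converts this into a linear bound on its derivative, by the classical argument behind Bernstein's inequality.

\begin{proof}[Proof of Theorem \ref{mass}]
Set $\kappa=(m/(t_2-t_1))^{1/2}$ and $y=\Lambda m/\kappa$. Let $F(\lambda)$ be the upper right entry of $Y_y(t_2,t_1;\lambda)$. Then $F$ is entire, $|F|\le1$ on $\R$, and $|F|\le e^{Km}$ for $|\lambda|\le\kappa^{1/2}$. The two-constants theorem in the upper and lower half-disks gives
$$
\log|F(\lambda)|\le CKm\,\kappa^{-1/2}|\im\lambda|,\qquad|\lambda|\le\tfrac12\kappa^{1/2}.
$$
Hence $F$ is bounded by an absolute constant on the circle $|\lambda|=\kappa^{1/2}/(2m)$. By Cauchy's estimate, $|F'(0)|\le Cm\kappa^{-1/2}$. On the other hand, $\mathcal V$ vanishes at $\lambda=0$, so that
$$
F'(0)=i\int_{t_1}^{t_2}q(t,y)\,dt.
$$
Since $u_t=iq_x$, we also have
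$$
\left|\int_{t_1}^{t_2}\left(q(t,y)-G(t)\right)dt\right|=\left|\int_0^y\left(u(t_2,x)-u(t_1,x)\right)dx\right|\le2(ym)^{1/2}=2\Lambda^{1/2}m\kappa^{-1/2}.
$$
As $m\kappa^{-1/2}=m^{3/4}(t_2-t_1)^{1/4}$, this proves (\ref{holder}).

Finally, we integrate the first law in (\ref{MP}) and move the derivative from $\int_0^tG\,ds$ onto $\bar h$. By (\ref{holder}),
$$
m\le1+M(0)+Cm^{3/4}T^{1/4}\left(\|h\|_{L^\infty}+\|h'\|_{L^1}\right).
$$
Young's inequality gives (\ref{massbound}).
\end{proof}

\section{Estimates on the energy norm}

Let $u$ be a strong solution on $[0,T]$ with
\begin{equation}\label{data}
T+\|u_0\|_{H^1}+\|h'\|_{L^2(0,T)}\le R.
\end{equation}
In this section, constants depend only on $R$ unless stated otherwise. We have $|h|\le C$. By Theorem \ref{mass}, there is a constant $m$ with $1+M(t)\le m$ on $[0,T]$. We define
$$
\omega:=\left(1+|h'|^2+|G|^2\right)^{1/2},\qquad\Phi(t):=1+\int_0^t\omega^2ds.
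$$
The function $\Phi$ is continuous and strictly increasing. By (\ref{MP}) and (\ref{energy}),
\begin{equation}\label{PE}
|P(t)-\Phi(t)|\le C,\qquad|E(t)|\le C\Phi(t).
\end{equation}

Our goal is to bound $\Phi(T)$. We first show that $\Phi$ controls the $H^1$ norm. We then show that growth of $\Phi$ produces eigenvalues in $\Omega$ at many different scales, which the mass does not allow.

\subsection{Transformation of the boundary system}

The coefficients $2zh$ and $2z^2\bar h$ in (\ref{tsys}) are too large to be treated as perturbations over a time of order one. We remove them by two triangular transformations, the first of which is the one used in Lemma \ref{trace}. At $x=0$, set
\begin{equation}\label{AB}
b=\beta-\frac{ha}{2iz},\qquad A=e^{iM(t)/2}\left(a+\frac i2\bar hb\right),\qquad B=|z|^{1/2}e^{iM(t)/2}b,
\end{equation}
and $W=|A|^2+|B|^2$.

\begin{lem}\label{damping}
Let $z\in\Omega$ satisfy $\kappa:=|z|\ge1$ and $-\im(z^2)\ge\nu\kappa^2$ with $\nu>0$. Then
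\begin{equation}\label{Aeq}
|A'|\le C\kappa^{-1}\omega|A|+C\kappa^{1/2}\omega|B|,
\end{equation}
and, with a constant $C_\nu$ which also depends on $\nu$,
\begin{equation}\label{Weq}
W'+\nu\kappa^2|B|^2\le C_\nu\kappa^{-1}\Phi'W,\qquad(|B|^2)'+\nu\kappa^2|B|^2\le C_\nu\kappa^{-1}\Phi'W.
\end{equation}
\end{lem}

\begin{proof}
From (\ref{tsys}) we obtain
$$
a_t=\tfrac12h\bar Ga+(iz\bar G-2z^2\bar h)b,\qquad b_t=\left(-4iz^2-\tfrac12h\bar G\right)b+\Gamma a,
$$
where
$$
\Gamma=iG+\tfrac12|h|^2h-\frac{2h'+h^2\bar G}{4iz}.
$$
The terms of order $z^2$ cancel in the derivative of $a+\frac i2\bar hb$:
$$
\left(a+\tfrac i2\bar hb\right)_t=\left(\tfrac12h\bar G+\tfrac i2\bar h\Gamma\right)a+\left(iz\bar G-\tfrac i4|h|^2\bar G+\tfrac i2\bar h'\right)b.
$$
By (\ref{MP}), the coefficient of $a$ equals $-\frac i2M'+\mathcal O(\omega/\kappa)$. This gives (\ref{Aeq}). Since $|M'|+|\Gamma|\le C\omega$, we also have
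$$
|B'+4iz^2B|\le C\omega|B|+C\kappa^{1/2}\omega|A|.
$$
Now (\ref{Weq}) follows from $\re(-4iz^2)\le-4\nu\kappa^2$, Young's inequality, and $\omega\le\omega^2=\Phi'$.
\end{proof}

\subsection{Control of the energy norm by the boundary flux}

\begin{lem}\label{control}
For every $t\in[0,T]$, we have $\|u_x(t)\|_{L^2}\le C\Phi(t)$.
\end{lem}

\begin{proof}
Fix $t_*\in[0,T]$. Let $\varepsilon$ be a small absolute constant and $N$ a large constant, both chosen below. Take $\delta_1\in(0,\delta_0]$ with $\delta_1^2m\le\varepsilon$. By (\ref{hardy}), there is $\kappa$ such that
\begin{equation}\label{kappa}
N\Phi(t_*)\le\kappa\le Ne^{4m/\delta_1^2}\Phi(t_*),\qquad\delta(\kappa;u(t_*))\le\delta_1.
\end{equation}
We consider $a(t,x;z)$ for $z=-\kappa e^{-i\gamma}$, $0<\gamma\le\pi/4$, on the rectangle $\Pi=[0,t_*]\times[0,\infty]$. It is continuous in $(t,x,\gamma)$ and equals $1$ at $x=\infty$.

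{\em Step 1: $a$ does not vanish on the boundary of $\Pi$.} On the side $t=t_*$, this follows from Lemma \ref{gap}. For the other two sides, we follow $w=\kappa^{1/2}\beta/a$ along a single path. The path comes in from $x=\infty$ along $t=0$, with parameter $s=-\kappa x$, and continues along $x=0$, with parameter $s=\kappa^2t$. On the first leg, $w$ solves (\ref{ric}) with the coefficients (\ref{xcoeff}), and $\delta(\kappa;u_0)\le C\kappa^{-1/2}$. On the second leg, by (\ref{tsys}), it solves (\ref{ric}) with
$$
\re\zeta=4\sin2\gamma+\frac{2|h|^2\sin\gamma}\kappa,\qquad f_1=\frac{2zh+iG}{\kappa^{3/2}},\qquad f_2=e^{i\gamma}\,\frac{2\bar zh+iG}{\kappa^{3/2}}.
$$
Here we can take $f=\kappa^{-3/2}(6\kappa|h|+|G|)$, whose integral over a unit interval in $s$ is at most $C(\Phi(t_*)/\kappa)^{1/2}\le CN^{-1/2}$. For large $N$, Proposition \ref{riccati} applies to the whole path. Hence $|w|<1$ and $a\ne0$ on it.

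{\em Step 2: if $\gamma$ is small enough, then $a$ does not vanish on $\Pi$.} The set of functions $u(t)$ is compact in $L^2$. So there is $x_0$ such that $\|u(t)\|_{L^2(x_0,\infty)}\le\delta_0$ for all $t$. By Lemma \ref{gap}, $|w|<1$ for $x\ge x_0$ and all $\gamma$. On $[0,x_0]$, the coefficients (\ref{xcoeff}) converge in $L^1$ as $\gamma\to0$, uniformly in $t$. By the identity in (\ref{disk}), the limiting equation preserves the closed unit disk. Continuous dependence gives $|w|\le2$ on $[0,x_0]$ for all $t$ when $\gamma$ is small.

{\em Step 3: the mass at high frequencies is small.} By Step 1, the winding number of $a$ along the boundary of $\Pi$ does not depend on $\gamma$. By Step 2, it is zero. We now take $\gamma=\pi/4$. Then $\mathcal L(u(t_*))-\mathcal L(u_0)$ is the increment of a continuous branch of $\log a(t,0;z)$ over $[0,t_*]$.

Since $|w|<1$ at $x=0$, the definitions (\ref{AB}) give
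$$
A=e^{iM/2}a\left(1+\mathcal O(\kappa^{-1/2})\right),\qquad|B|\le C|A|.
$$
As $\Phi(t_*)\le\kappa$, the first inequality in (\ref{Weq}) yields
$$
\max_{[0,t_*]}W+\kappa^2\int_0^{t_*}|B|^2dt\le C|A(0)|^2.
$$
By (\ref{Aeq}) and the Cauchy--Schwarz inequality, $|A(t)-A(0)|\le CN^{-1/2}|A(0)|$ on $[0,t_*]$. For large $N$ we conclude that
$$
\left|\mathcal L(u(t_*))+\tfrac i2M(t_*)\right|\le\left|\mathcal L(u_0)+\tfrac i2M(0)\right|+CN^{-1/2}.
$$
Integration by parts gives $|\xi\hat u_0|\le|u_0(0)|+|\widehat{u_0'}|$, hence $\int|\xi|^{1/2}|\hat u_0|^2d\xi\le C$. By the upper bound in (\ref{quadratic}), the first term on the right is at most $C\kappa^{-1/2}$. The lower bound in (\ref{quadratic}) now gives
\begin{equation}\label{high}
\int_{|\xi|\ge\kappa}|\hat u(t_*)|^2d\xi\le C_*\varepsilon+CN^{-1/2},
\end{equation}
where $C_*$ is absolute.

{\em Step 4: the energy is coercive.} Write $u(t_*)=u_{\rm lo}+u_{\rm hi}$, where $u_{\rm lo}$ contains the frequencies $|\xi|<\kappa$. All norms below are taken on $\R^+$, where $\|f\|_{L^6}^6\le4\|f\|_{L^2}^4\|f'\|_{L^2}^2$. We have $\|\partial_xu_{\rm lo}\|_{L^2}\le C\kappa$ and $\|\partial_xu_{\rm hi}\|_{L^2}\le\|u_x\|_{L^2}+C\kappa$. We choose $\varepsilon$ small and then $N$ large, so that (\ref{high}) implies
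$$
\|u\|_{L^6}^6\le\tfrac14\|u_x\|_{L^2}^2+C\kappa^2.
$$
Since $E\ge\frac12\|u_x\|_{L^2}^2-\|u\|_{L^6}^6$, the lemma follows from (\ref{PE}) and (\ref{kappa}).
\end{proof}

When $\Phi$ is large, the momentum is too large for the energy. This forces an approximate eigenvalue at the scale $\Phi$.

\begin{cor}\label{approx}
There are positive constants $c_0$, $C_0$ with the following property. Let
$$
\mathcal K:=\{z\in\Omega:\ -\im(z^2)\ge c_0^2,\ |z|\le C_0\}.
$$
If $\Phi(t)$ exceeds a constant, then there is $z\in\Phi(t)\mathcal K$ with $|a(t,0;z)|\le C\Phi(t)^{-1/2}$.
\end{cor}

\begin{proof}
Write $\Phi=\Phi(t)$ and $v(x)=\Phi^{-1/2}u(t,x/\Phi)$. The scattering coefficient of $v$ at $z$ equals that of $u(t)$ at $\Phi z$. By Lemma \ref{control} and (\ref{PE}),
$$
\|v\|_{H^1}\le C,\qquad|P(v)-1|+|E(v)|\le C\Phi^{-1},\qquad|v(0)|\le C\Phi^{-1/2}.
$$
Subtracting $v(0)e^{-x}$ and approximating, we find $\tilde v\in C_c^\infty(\R^+)$ with $\|v-\tilde v\|_{H^1}\le C\Phi^{-1/2}$. For large $\Phi$, the function $\tilde v$ satisfies $M<m$, $P>0$, and $P^2-ME\ge\frac12$. By Corollary \ref{conseq}(iii), it has an eigenvalue in $\mathcal K$, for suitable $c_0$ and $C_0$. The Lipschitz estimate of Lemma \ref{jost} completes the proof.
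\end{proof}

\subsection{Doubling times of the boundary flux}

For integers $k\ge0$ with $2^k\le\Phi(T)$, define $t_k$ by $\Phi(t_k)=2^k$, and set $\Delta_k=t_{k+1}-t_k$. The natural time scale at this stage is $4^{-k}$. The next lemma excludes long stretches of self-similar growth. The reason is that a large positive momentum drives the mass away from the boundary.

\begin{lem}\label{doubling}
There is a constant $k_0$ with the following property. For every $\Theta\ge1$ there is an integer $n$, depending only on $\Theta$ and $R$, such that if $k_1\ge k_0$ and $t_{k_1+n}$ is defined, then $\Delta_k\ge\Theta4^{-k}$ for some $k$ with $k_1\le k<k_1+n$.
\end{lem}

\begin{proof}
Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Set $\chi_L(x)=\chi(x/L)$ and $P_L=\int\chi_Lp\,dx$. By Lemma \ref{control}, for every interval $S\subset\R^+$,
\begin{equation}\label{basic}
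\|u\|_{L^\infty}^2+\|q\|_{L^2}+\|J\|_{L^1}\le C\Phi,\qquad\int_S|p|\,dx\le C\|u\|_{L^2(S)}\Phi.
\end{equation}
Hence (\ref{locmom}) gives, for $s<t$,
\begin{equation}\label{PL}
\left|P_L(t)-P_L(s)-\Phi(t)+\Phi(s)\right|\le C+C\int_s^t\left(\frac{\Phi^2}L+\frac1{L^3}\right)dt'.
\end{equation}
We first apply this on $[t_k,t_{k+1}]$ with $L=\sigma2^{-k}$, $0<\sigma<1$. By (\ref{basic}), $|P_L|\le C\sigma^{1/2}2^k$ there, so that
$$
2^k\le C\sigma^{1/2}2^k+C+C\sigma^{-3}8^k\Delta_k.
$$
Choosing $\sigma$ small and $k_0$ large, we obtain
\begin{equation}\label{lower}
\Delta_k\ge c\,4^{-k},\qquad k\ge k_0.
\end{equation}

Suppose now that $\Delta_i<\Theta4^{-i}$ for all $k_1\le i<k_1+n$, and put $\tau=t_{k_1+n}$. We shall choose a large $r$, then $\varepsilon\in(0,\frac12)$, and then a large integer $n_1$, all depending only on $\Theta$ and $R$. For an integer $j\ge k_1$ with $k:=j+n_1<k_1+n$, set
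$$
L_0=2^{-j},\qquad L=r2^{-k},
$$
where $n_1$ is so large that $2L\le L_0$. The intervals $[\varepsilon L,4L_0]$ are disjoint when $j$ runs over a suitable arithmetic progression. If $n$ is large enough, we can therefore fix $j$ so that
\begin{equation}\label{annulus}
\int_{\varepsilon L}^{4L_0}\rho(\tau,x)\,dx\le\varepsilon.
\end{equation}

For $t\in[t_i,t_{i+1}]$ with $j\le i<k_1+n$, the bound (\ref{PL}) with $s=t_j$ gives
$$
P_{L_0}(t)\ge\Phi(t)-C\Theta(i-j+1)2^j.
$$
Thus $P_{L_0}\ge\Phi/2$ on $[t_k,\tau]$ if $n_1$ is large.

Next, $\int_{t_k}^\tau\Phi\,dt\le4\Theta2^{-k}$. We apply (\ref{locmass}) with the weight $\chi_{2L_0}-\chi_{L/2}$, which vanishes at $x=0$, and use (\ref{annulus}). This yields
$$
\int_L^{2L_0}\rho(t,x)\,dx\le\varepsilon+\frac{C\Theta}r,\qquad t\in[t_k,\tau].
$$
If $r$ is large and $\varepsilon$ is small, then (\ref{basic}) gives $|P_{L_0}-P_L|\le\Phi/4$. Hence $P_L\ge\Phi/4$ on $[t_k,\tau]$.

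Finally, we use (\ref{locmass}) with the weight $\phi(x)=\chi_{L_0}(x)\int_0^x\chi_L\,dy$. It vanishes at $x=0$, is supported in $[0,2L_0]$, and satisfies
$$
0\le\phi\le\min\{x,2L\},\qquad|\phi'-\chi_L|\le CL/L_0=Cr2^{-n_1}.
$$
By (\ref{current}), for large $n_1$,
$$
\frac d{dt}\int\phi\rho\,dx\ge2P_L-Cr2^{-n_1}\Phi\ge\frac\Phi4\qquad\mbox{on }[t_k,\tau].
$$
Integrating, and using (\ref{lower}) and (\ref{annulus}), we arrive at
$$
\frac c4\,2^{-k}\le\int\phi\rho(\tau)\,dx\le\varepsilon L(m+2)=\varepsilon r(m+2)2^{-k}.
$$
This is impossible if $\varepsilon$ is small enough in terms of $r$.
\end{proof}

\subsection{Counting of eigenvalues}

During a long doubling time, the damping in Lemma \ref{damping} makes $B$ small. An approximate eigenvalue present at that moment then survives a prescribed further growth of $\Phi$.

\begin{lem}\label{persist}
For every $K\ge1$ there is an integer $n(K)$, depending only on $K$ and $R$, with the following property. If $k\ge n(K)$ and $t_{k+n(K)}$ is defined, then there are $\tau\in[t_k,t_{k+n(K)}]$ and $z\in\Phi(\tau)\mathcal K$ such that
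$$
|a(t,0;z)|<e^{-3m}\quad\mbox{for all }t\in[\tau,T]\mbox{ with }\Phi(t)\le K\Phi(\tau).
$$
\end{lem}

\begin{proof}
Let $N$ be a large integer. If $n(K)$ is large in terms of $N$, then Lemma \ref{doubling} gives an index $i$, $k\le i<k+n(K)$, with $\Delta_i\ge N^24^{-i}$. We divide $[t_i,t_{i+1}]$ into $N$ equal parts. One of them, say $[s,\tau]$, satisfies
$$
\tau-s\ge N4^{-i},\qquad\Phi(\tau)-\Phi(s)\le2^i/N.
$$
Let $z\in\Phi(\tau)\mathcal K$ be given by Corollary \ref{approx} at time $\tau$. Then $|z|$ is comparable to $2^i$, and Lemma \ref{damping} applies with $\nu=c_0^2/C_0^2$. By (\ref{jostbound}), $W\le C$ at all times. The second inequality in (\ref{Weq}), integrated over $[s,\tau]$, gives
$$
|B(\tau)|^2\le Ce^{-cN}+C/N.
$$
By (\ref{AB}) and the choice of $z$, we have $|A(\tau)|\le C2^{-i/2}$. Thus $W(\tau)\le C(N^{-1}+2^{-k})$. If $t\ge\tau$ and $\Phi(t)\le K\Phi(\tau)$, then the first inequality in (\ref{Weq}) yields
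$$
|a(t,0;z)|^2\le CW(t)\le Ce^{CK}\left(N^{-1}+2^{-k}\right).
$$
It remains to choose $N$, and then $n(K)$, large enough.
\end{proof}

We can now close the estimate.

\begin{lem}\label{apriori}
Every strong solution on $[0,T]$ with (\ref{data}) satisfies
$$
\max_{[0,T]}\|u(t)\|_{H^1}+\|G\|_{L^2(0,T)}\le C(R).
$$
\end{lem}

\begin{proof}
We prove by induction on $j\ge0$ that there is an integer $n_j$, depending only on $j$ and $R$, with the following property. If $k\ge n_j$ and $t_{k+n_j}$ is defined, then there are $t\in[t_k,t_{k+n_j}]$ and $\zeta_1,\dots,\zeta_j\in\Omega$ such that
$$
|\zeta_1|\ge c_02^k,\qquad|\zeta_{i+1}|\ge4|\zeta_i|,\qquad|a(t,0;\zeta_i)|<e^{-3m}.
$$
For $j=0$ there is nothing to prove, and we take $n_0=0$. Assume the claim for $j$. Fix an integer $d\ge1$ with $c_02^d\ge4C_0$, and set
$$
K=2^{n_j+d+1},\qquad n_{j+1}=n(K)+n_j+d.
$$
Let $k\ge n_{j+1}$, with $t_{k+n_{j+1}}$ defined, and take $\tau$ and $z$ from Lemma \ref{persist}. Let $k'$ be the least integer with $2^{k'}\ge2^d\Phi(\tau)$. Then $k\le k'\le k+n(K)+d$, so the claim for $j$ applies to $k'$. It gives a time $t\ge\tau$ with
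$$
\Phi(t)\le2^{k'+n_j}\le K\Phi(\tau),
$$
and $j$ points whose moduli are at least $c_02^{k'}\ge4C_0\Phi(\tau)\ge4|z|$. By Lemma \ref{persist}, we also have $|a(t,0;z)|<e^{-3m}$. Since $|z|\ge c_02^k$, adding $z$ as the first point proves the claim for $j+1$.

For $j>m$, the conclusion of the claim contradicts Corollary \ref{conseq}(ii). Hence $t_{2n_j}$ is not defined for such $j$, that is, $\Phi(T)<4^{n_j}$. Lemma \ref{control} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

It remains to combine Lemma \ref{apriori} with a local theory. The local theorem of \cite{EGT} is stated for (\ref{opposite}), so we give a direct argument for (\ref{dnls}). We start with an estimate for differences.

\begin{prop}\label{difference}
Let $u_1,u_2$ be solutions with boundary data $h_1,h_2\in H^1(0,T)$. Set $v=u_1-u_2-(h_1-h_2)e^{-x}$ and $N=\|u_1\|_{H^1}+\|u_2\|_{H^1}$. Then, for almost every $t$,
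\begin{align}
\left|\frac d{dt}\|v\|_{L^2}\right|&\le CN\left(\|\partial_xu_1\|_{L^\infty}+\|\partial_xu_2\|_{L^\infty}\right)\|v\|_{L^2}\nonumber\\
&\quad+C(1+N^2)\left(|h_1-h_2|+|h_1'-h_2'|\right).\label{diff}
\end{align}
In particular, solutions are unique.
\end{prop}

\begin{proof}
We have $v\in C([0,T];H_0^1)$ and $v_t\in L^2(0,T;H^{-1})$, so the usual energy identity is valid. Write
$$
|u_1|^2u_1-|u_2|^2u_2=\alpha_1(u_1-u_2)+\alpha_2\overline{(u_1-u_2)},
$$
where $\alpha_1$ and $\alpha_2$ are the averages of $2|u|^2$ and $u^2$ over the segment from $u_2$ to $u_1$. Since $\alpha_1$ is real and $v$ vanishes at $x=0$,
$$
\re\int\bar v\,(\alpha_1v+\alpha_2\bar v)_x\,dx=\frac12\re\int\left(\partial_x\alpha_1|v|^2+\partial_x\alpha_2\,\bar v^2\right)dx.
$$
This gives the first term in (\ref{diff}). The terms containing $(h_1-h_2)e^{-x}$ give the second one.
\end{proof}

\begin{prop}\label{local}
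Let $u_0\in H^2(\R^+)$, and let $h$ be smooth with $h(0)=u_0(0)$. Then there is a strong solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\|u(t)\|_{H^2}$ is unbounded on it.
\end{prop}

\begin{proof}
Extend $h$ smoothly to $t<0$, and put $H=h(t)e^{-x}$ and $u=v+H$. Let $\Pi_n$ be the spectral projection of the Dirichlet operator $-\partial_x^2$ onto $[0,n]$. In the range of $\Pi_n$ we solve the ordinary differential equation
$$
v_t=iv_{xx}+\Pi_n\left[-(|u|^2u)_x+iH_{xx}-H_t\right],\qquad v(0)=\Pi_n(u_0-H(0)).
$$
We differentiate it in $t$ and integrate by parts as in Proposition \ref{difference}. On bounded time intervals this gives
$$
\left|\frac d{dt}\|v_t\|_{L^2}^2\right|\le C\|u\|_{L^\infty}\|u_x\|_{L^\infty}\|v_t\|_{L^2}^2+C(1+\|u\|_{H^1}^2)\|v_t\|_{L^2}.
$$
We also have
$$
\|v_{xx}\|_{L^2}\le\|v_t\|_{L^2}+C(1+\|u\|_{H^1}^3),\qquad\frac d{dt}\|v\|_{H^1}^2=2\re\int(\bar v-\bar v_{xx})v_t\,dx.
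$$
Hence $Z=\|v\|_{H^1}^2+\|v_t\|_{L^2}^2$ satisfies $|Z'|\le C(1+Z)^3$, uniformly in $n$. The approximations are therefore bounded in $L^\infty_tH^2\cap W^{1,\infty}_tL^2$ on an interval around $t=0$, whose length depends only on $h$ and on a bound for $\|u_0\|_{H^2}$. A subsequence converges weakly, and strongly in $C_tH^1_{\rm loc}$, to a solution.

The initial values of $Z$ converge, so the limit satisfies $Z(t)\le Z(0)+C|t|$. Together with weak continuity, this shows that $(v,v_t)$ is continuous in $H^1\times L^2$ at $t=0$. By the equation, $v$ is continuous in $H^2$ at $t=0$. By uniqueness, the argument can be restarted at any time. This proves both assertions.
\end{proof}

We next derive a Strichartz bound for a strong solution on $[0,T]$ with (\ref{data}). Following \cite{Hayashi,HO92}, we set
$$
\phi=e^{-i\int_x^\infty\rho\,dy}\,u,\qquad\psi=e^{-i\int_x^\infty\rho\,dy}\left(u_x+\tfrac i2\rho u\right)=\phi_x-\tfrac i2\rho\phi.
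$$
Using $\rho_t+J_x=0$, one finds
$$
i\phi_t+\phi_{xx}=i\phi^2\bar\psi,\qquad i\psi_t+\psi_{xx}=-i\psi^2\bar\phi.
$$
The first equation gives $\psi_x=-i\phi_t+i\phi^2\bar\psi-\frac i2(\rho\phi)_x$. Since $\phi(t,0)=he^{-iM}$, it follows from (\ref{MP}) that the Neumann value of $\psi$ is
\begin{equation}\label{neumann}
\mathcal N=e^{-iM}\left(-ih'+\mathcal P(h,G)\right),\qquad G=e^{iM}\psi(t,0)+\tfrac i2|h|^2h.
\end{equation}
Here $\mathcal P$ is a fixed polynomial in $h,\bar h,G,\bar G$, of degree one in $(G,\bar G)$. The computation of the trace is justified by mollification in $t$. Thus the even extension of $\psi$ satisfies
$$
i\psi_t+\psi_{xx}=-i\psi^2\bar\phi+2\mathcal N(t)\delta(x)
$$
on the line, where $\delta(x)$ is the Dirac mass.

For an interval $I=[s,s']$, let $S(I)=L^\infty(I;L^2)\cap L^4(I;L^\infty)$. The one-dimensional Strichartz inequality \cite{Caz} bounds the $S(I)$ norm of a solution by the $L^2$ norm of its initial value and the $L^{4/3}(I;L^1)$ norm of the source. By mollification in $x$, it also applies to sources which are finite measures in $x$. Hence
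\begin{equation}\label{strichartz}
\|\psi\|_{S(I)}\le C\left(\|\psi(s)\|_{L^2}+\|\psi^2\phi\|_{L^{4/3}(I;L^1)}+\|\mathcal N\|_{L^{4/3}(I)}\right).
\end{equation}
By Lemma \ref{apriori}, the right-hand side is at most $C(R)$. Therefore
\begin{equation}\label{Xbound}
\|u\|_{\mathcal X_T}\le C(R).
\end{equation}

Suppose that $T_*<\infty$ in Proposition \ref{local}. Then (\ref{Xbound}) holds uniformly for $T<T_*$. We apply (\ref{diff}) to $u(t+\varepsilon)$ and $u(t)$, use Gronwall's inequality, divide by $\varepsilon$, and let $\varepsilon\to0$. This bounds $\|u_t\|_{L^2}$, and hence $\|u\|_{H^2}$, on $[0,T_*)$, which is a contradiction. So all strong solutions are global.

Now let $u_1,u_2$ be strong solutions on $[0,T]$ whose data satisfy (\ref{data}), and let $d$ be the distance between their data in $H^1(\R^+)\times H^1(0,T)$. From here on, constants may depend on $R$ and $T$. By (\ref{diff}) and (\ref{Xbound}), we have $\|u_1-u_2\|_{L^2}\le Cd$ on $[0,T]$. The gauge factors and the masses therefore differ by at most $Cd$, and
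$$
\|\phi_1-\phi_2\|_{L^\infty}+\|u_1-u_2\|_{H^1}\le C\|\psi_1-\psi_2\|_{L^2}+Cd.
$$
By (\ref{neumann}),
$$
|\mathcal N_1-\mathcal N_2|\le C|h_1'-h_2'|+C\|\psi_1-\psi_2\|_{L^\infty}+Cd\left(1+|h_1'|+|G_1|\right).
$$
Applying the Strichartz inequality to $\psi_1-\psi_2$ on an interval $I=[s,s']$ with $|I|\le1$, we obtain
$$
\|\psi_1-\psi_2\|_{S(I)}\le C\|\psi_1(s)-\psi_2(s)\|_{L^2}+Cd+C|I|^{1/2}\|\psi_1-\psi_2\|_{S(I)}.
$$
The last term can be absorbed when $|I|$ is less than a constant. Iterating over finitely many intervals, we conclude that
\begin{equation}\label{lipschitz}
\|u_1-u_2\|_{\mathcal X_T}\le Cd.
\end{equation}

Finally, any compatible pair $(u_0,h)\in H^1(\R^+)\times H^1(0,T)$ is a limit of compatible pairs with $u_0\in H^2(\R^+)$ and smooth $h$. Indeed, one approximates the two functions separately and corrects the first one by a multiple of $e^{-x}$. By (\ref{lipschitz}), the corresponding strong solutions converge in $\mathcal X_T$ to a solution of (\ref{dnls}), and (\ref{lipschitz}) persists in the limit. The solution is unique by Proposition \ref{difference}. Since $T$ is arbitrary, Theorem \ref{main} is proved. \qed

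\end{document}
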